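\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\startproof{\medskip\noindent{\bf Proof: }}
\def\endproof{\hfill$\square$\medskip}
\def\R{\mathbb R}
\def\guide#1{\noindent{\bf Reading Guide:} #1\medskip}

\title{Five Point Energy Minimization\\ at Every Riesz Exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the minimizers of the Riesz $s$-energy of five points on the sphere for
every $s>0$. A square pyramid is the unique minimizer on the whole half-line
beyond the transition exponent $15.048\ldots$, which completes the
Melnyk--Knop--Smith conjecture. The proof can be checked by hand. We also
disprove the analogous conjecture for completely monotonic potentials.
\end{abstract}

\section{Introduction}

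\subsection{History and Context}

For $s>0$, the {\it Riesz energy\/} of distinct points $q_1,\dots,q_5$ on the unit
sphere $S^2$ is
$$R_s=\sum_{i<j}\|q_i-q_j\|^{-s}.$$
Minimizing $R_1$ is the five electron case of Thomson's problem [{\bf Th}].
For $a,b\in(-1,1)$, let $X(a,b)$ be the configuration
$$(0,0,1),\qquad (\pm\sqrt{1-a^2},\,0,\,-a),\qquad (0,\,\pm\sqrt{1-b^2},\,-b).$$
Then $X(0,1/2)$ is the {\it triangular bi-pyramid\/} (TBP), and $X(h,h)$ is a
square pyramid, or {\it four pyramid\/} (FP). The computations of Melnyk, Knop and
Smith [{\bf MKS}] led to the conjecture that the TBP is optimal up to
$s\approx15.048$ and that an FP is optimal from then on. The closest earlier results
are these.

\begin{itemize}
\item Dragnev, Legg and Townsend [{\bf DLT}] proved that the TBP minimizes the
logarithmic energy. Dragnev and Musin [{\bf DM}] classified the critical points of
that energy, and raised the same question for Riesz energies.
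\item Schwartz settled $s=1,2$ in [{\bf S1}]. In [{\bf S2}] he proved the
conjecture for $0<s<15+\frac{25}{512}$, an interval which ends just after the
transition, and he showed that the TBP is also optimal for $-2<s<0$. These proofs are
computer-assisted.
\item Bondarenko, Hardin and Saff [{\bf BHS}] proved that minimizers converge to
$X(0,0)$ as $s\to\infty$. This does not identify them for any finite $s$.
\item Kryvonos, Liehr and Taylor [{\bf KLT}] recently solved the eight point
problem for all $s>-2$, again with a computer.
\end{itemize}
As far as we know, the five point minimizer had not been determined for any
$s>15+\frac{25}{512}$.

\subsection{The Main Results}

Uniqueness always means uniqueness up to isometry. Let $h=h(s)$ be the unique root in
$(0,1)$ of
\begin{equation}\label{height}
(1-h)^{1+s/2}=(2+2^{-s/2})\,h .
\end{equation}

\begin{theorem}[Main]\label{main}
There is a number $s_*>15$ with the following properties.
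\begin{enumerate}
\item If $0<s<s_*$, the only minimizer of $R_s$ is the TBP.
\item If $s=s_*$, the minimizers are the TBP and $X(h,h)$.
\item If $s_*<s<\infty$, the only minimizer is $X(h,h)$.
\end{enumerate}
\end{theorem}

Necessarily $s_*$ is Schwartz's constant, so $s_*<15+\frac{25}{512}$. The new
assertion is Statement 3 beyond that bound, but our proof covers all $s>0$ and does
not use [{\bf S2}]. Together with [{\bf DLT}] and the negative exponents in
[{\bf S2}], this solves the five point problem for all $s>-2$.

The key step concerns all critical points of the energy.

\begin{theorem}[Symmetry]\label{symm}
Let $s>0$. A critical configuration of $R_s$ is either isometric to some $X(a,b)$, or
else lies on a great circle and is not a local minimizer.
\end{theorem}

For $s\le10$ we show further that the only critical configurations off a great
circle are the TBP and $X(h,h)$.

Ballinger {\it et al.\/} [{\bf BBCGKS}, \S 2.1] conjectured that the TBP or an FP is
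optimal for every completely monotonic function of squared distance. This
already fails for a sum of two power laws.

\begin{theorem}\label{mix}
For all large $P$, neither the TBP nor any FP minimizes $2^{10}R_{20}+2^PR_{2P}$.
\end{theorem}

Counterexamples to the corresponding conjectures for eight points on $S^2$, and (due
to Cohn) for ten points on $S^3$, appear in [{\bf KLT}].

\subsection{Verification}

After the preliminaries in \S2, the proof has six parts which can be read separately.
Notation introduced inside a part is local to it.

\medskip\noindent{\bf Part 0, Assembly (\S3):} We deduce Theorem \ref{main} from
the other parts, and prove Theorem \ref{mix}.

\medskip\noindent{\bf Part 1, Symmetry (\S4):} We prove Theorem \ref{symm}.
The mirror planes are suggested by [{\bf DLT}]. Two ideas come from the logarithmic
case in [{\bf DM}]: the force equations give a matrix of low rank, and convexity
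limits how many values its parameters can take. Here the matrix has rank two rather
than one, and different arguments are needed.

\medskip\noindent{\bf Parts 2--5, Two Variables (\S\S5--8):} We study the family
$X(a,b)$, which is also the target of the symmetrization in [{\bf S2}].

\medskip
The only numerical work consists of evaluating elementary functions at a few dozen
stated points, for which a calculator suffices.

\section{Preliminaries}

\subsection{Normalization}

Throughout the paper,
$$p=s/2,\qquad r=p+1,\qquad D_{ij}=1-q_i\cdot q_j,\qquad
E_p=\sum_{i<j}D_{ij}^{-p}=2^pR_s.$$
Minimizers exist, because $E_p$ blows up at collisions. The energy of $X(a,b)$ is
\begin{align*}
E_p(a,b)={}&2(1+a)^{-p}+2(1+b)^{-p}+4(1-ab)^{-p}\\
&+(2-2a^2)^{-p}+(2-2b^2)^{-p}.
\end{align*}
The TBP has energy $B(p)=6+3(2/3)^p+2^{-p}$. By symmetry we always take $a\le b$.

\subsection{The Critical Equations}

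Put
$$t=ab,\qquad x=\frac{a(1+b)}{1+a},\qquad y=\frac{b(1+a)}{1+b},\qquad
\psi(u)=1-2u(2-2u)^{-r}.$$
Then $xy=t$, $1-x=(1-t)/(1+a)$ and $1-y=(1-t)/(1+b)$. We have
\begin{equation}\label{grad}
\partial_aE_p=2p\big[\,2b(1-t)^{-r}-(1+a)^{-r}\psi(a)\big].
\end{equation}
So the critical points of $E_p(a,b)$ are the solutions of
\begin{equation}\label{crit}
2b=(1-x)^r\psi(a),\qquad 2a=(1-y)^r\psi(b).
\end{equation}
Since $\psi(u)$ has the sign of $\frac12-u$, there are three kinds of critical point:
\begin{itemize}
\item the TBP, $(a,b)=(0,\frac12)$;
\item {\it inner\/} points, with $0<a\le b<\frac12$;
\item {\it outer\/} points, with $a<0$ and $b>\frac12$.
\end{itemize}
When $a=b$, Equation \ref{crit} reduces to Equation \ref{height}.

\subsection{The Hessian}

For $0<u<\frac12$ define
$$\chi(u)=-\frac{u\psi'(u)}{\psi(u)}=\frac{1-\psi(u)}{\psi(u)}\Big(1+\frac{ru}{1-u}\Big),
\qquad g(u)=1-\frac{ru}{1+u}-\chi(u).$$
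The function $g$ is strictly decreasing.

\begin{lemma}\label{hess}
At an inner critical point, the Hessian determinant of $E_p(a,b)$ has the sign of $H-1$,
where
$$H=p^2t+ry\,\chi(a)+\big(rx+(1-t)\chi(a)\big)\chi(b).$$
If $a<b$ then $g(a)>0>g(b)$. At any inner local minimum, $g(b)\le0$.
\end{lemma}

\startproof
Let $G(u)=u(1+u)^{-r}\psi(u)$, so that $g=uG'/G$. By Equation \ref{grad},
$a\partial_aE_p=2p[2t(1-t)^{-r}-G(a)]$. Hence $G(a)=G(b)=2t(1-t)^{-r}$ at a critical
point, and Rolle's Theorem gives the claim for $a<b$. In the coordinates
$(\log a,\log b)$ the Hessian is a positive multiple of
$$\begin{pmatrix}\gamma-g(a)&\gamma\\ \gamma&\gamma-g(b)\end{pmatrix},
\qquad \gamma=\frac{1+pt}{1-t}.$$
If $a=b$, then $-g(b)$ is an eigenvalue. Finally,
$\gamma-g(a)=\frac{rx}{1-t}+\chi(a)$, and likewise for $b$ and $y$. Since
$r^2t-(1+pt)^2=(1-t)(p^2t-1)$, the determinant is $(H-1)/(1-t)$.
\endproof

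\subsection{Two Estimates for Pyramids}

\begin{lemma}\label{pyr}
If $p=15/2$ then $E_p(h,h)>B(p)$. If $p\ge21/2$ then some FP has energy less than $5.9$.
\end{lemma}

\startproof
Equation \ref{height} gives
$$E_p(h,h)=(4+2^{1-p})(1-h^2)^{-p}\,\frac{1+h}{1-h},$$
and the right side increases with $h$. At $p=15/2$ we have $h>0.1393$, because
$0.8607^{8.5}>0.27940>0.1393\,(2+2^{-7.5})$. Hence $E_p(h,h)>6.1499$, whereas
$B(15/2)<6.1489$.

With $c=6/5$, the energy of $X(c/p,c/p)$ is
$4(1+c/p)^{-p}+(4+2^{1-p})(1-c^2/p^2)^{-p}$. This decreases in $p$, and is less than
$5.88$ at $p=21/2$.
\endproof

\section{Proof Assembly}

\guide{This is Part 0. The four theorems below are proved in \S\S5--8.}

\subsection{The Ingredients}

\begin{theorem}[Outer]
For $p\le21/2$ there is no outer critical point. For $p\ge21/2$ no outer critical point is a
global minimizer.
\end{theorem}

\begin{theorem}[Small Exponent]
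For $p\le5$ the only inner critical point is $(h,h)$, and it is not a local minimum.
\end{theorem}

\begin{theorem}[Large Exponent]
For $p\ge15/2$ no inner critical point with $a<b$ is a local minimum.
\end{theorem}

\begin{theorem}[Monotonicity]
If $p\ge5$ and $(a,b)$ is an inner local minimum of $E_p$, then $\partial_pE_p(a,b)<B'(p)$.
\end{theorem}

\subsection{Proof of the Main Theorem}

By the Symmetry and Outer Theorems, every minimizer is the TBP or an inner point.
Call $p$ {\it competitive\/} if some minimizer is inner. Let
$$f(p)=\min E_p-B(p)\le0.$$
The minimum may be taken over $(a,b)\in[0,\frac12]^2$, so $f$ is continuous. If
$f(p)<0$ then $p$ is competitive. By the Small Exponent Theorem, no $p\le5$ is competitive.

We claim that if $p_0$ is competitive, then $f(p_1)<0$ for all $p_1>p_0$. By the
Monotonicity Theorem, $f$ takes strictly smaller values immediately to the right of any
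competitive exponent. So $f(p')<0$ for some $p'\in(p_0,p_1)$. A point where $f$ attains
its minimum on $[p',p_1]$ is competitive, and therefore can only be $p_1$. This proves the claim.

For $p\ge15/2$, the Large Exponent Theorem leaves only the TBP and $X(h,h)$ as possible
minimizers. So such a $p$ is competitive exactly when $E_p(h,h)\le B(p)$. By Lemma
\ref{pyr}, $15/2$ is not competitive and $21/2$ is. By the claim, no $p\le15/2$ is competitive.
By continuity there is a least competitive exponent $p_*>15/2$, and the two candidates tie
there. For $p>p_*$ the claim gives $f(p)<0$, so only $X(h,h)$ remains. Take $s_*=2p_*$.
\endproof

\subsection{Proof of Theorem \ref{mix}}

The energy in question is $E_{10}+E_P$. As $P\to\infty$, its value at
$X(\frac1{2P},\frac14)$ tends to
$$6+2(4/5)^{10}+2^{-10}+(8/15)^{10}+2e^{-1/2}+4e^{1/8}<11.97.$$
Its value at the TBP always exceeds $12$. Suppose that FPs $X(u_P,u_P)$ have energy at
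most $12$ along a sequence $P\to\infty$. Then $4(1-u_P^2)^{-P}\le12$, so $u_P\to0$. Hence
their $E_{10}$ tends to a limit greater than $8$, while their $E_P$ is at least $4$. This is a
contradiction.
\endproof

\section{The Symmetry Theorem}

\guide{This is Part 1. We fix $p>0$ and a critical configuration $q_1,\dots,q_5$.}

\subsection{The Stress Matrix}

Put $\Omega_{ij}=D_{ij}^{-r}$ for $i\ne j$. Criticality means that we can choose the diagonal
entries of the symmetric matrix $\Omega$ so that $\sum_j\Omega_{ij}q_j=0$ for every $i$.

\begin{lemma}[A1]
$\Omega$ is not positive semidefinite.
\end{lemma}

\startproof
Let $q_1',\dots,q_5'$ be the unit vertices of a regular simplex in $\R^4$. Their energy
is $10(5/4)^{-p}$. Since $\sum_{i<j}D_{ij}\le25/2$ and the $D_{ij}$ are not all equal,
Jensen's inequality gives $E_p(q)>E_p(q')$. By convexity of $u\mapsto(1-u)^{-p}$,
$$0>E_p(q')-E_p(q)\ge p\sum_{i<j}\Omega_{ij}(q_i'\cdot q_j'-q_i\cdot q_j)
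=\frac p2\sum_{i,j}\Omega_{ij}\,q_i'\cdot q_j'.$$
This is impossible if $\Omega$ is positive semidefinite.
\endproof

If the points lie on the equator, lift each $q_i$ along its meridian to height
$\epsilon z_i$. The energy changes by $\frac p2\epsilon^2z^T\Omega z+O(\epsilon^4)$, so by
Lemma A1 we are not at a local minimum. (Compare [{\bf DM}], where degenerate configurations are excluded by another perturbation.)
From now on the points do not lie on a great circle.

\begin{lemma}[A2]
There are numbers $c_i>0$ and $\tau_i$, the latter not all zero, such that
\begin{gather}
D_{ij}^{-r}=c_ic_j(1-\tau_i\tau_j)\qquad(i\ne j),\label{factor}\\
\sum c_jq_j=0,\qquad \sum c_j\tau_jq_j=0,\qquad \sum c_j\tau_j=0.\label{rel}
\end{gather}
\end{lemma}

\startproof
Let $c=\Omega{\bf 1}$ be the vector of row sums. Then
$c_i=\sum_j\Omega_{ij}D_{ij}=\sum_{j\neq i}D_{ij}^{-p}>0$ and $\sum c_iq_i=0$. The linear
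relations among the $q_i$ form a plane. It has a basis $c,\nu$ with $\sum\nu_i=0$, and it
contains the columns of $\Omega$. Therefore
$$\Omega=A_1\,cc^T+A_2(c\nu^T+\nu c^T)+A_3\,\nu\nu^T.$$
The equation $\Omega{\bf 1}=c$ gives $A_1>0$ and $A_2=0$, and then Lemma A1 gives $A_3<0$.
Replace $c$ by $\sqrt{A_1}\,c$, and define $\tau_i$ by $c_i\tau_i=\sqrt{-A_3}\,\nu_i$.
\endproof

\subsection{The First Mirror}

Taking the dot product of Equation \ref{rel} with $q_i$, we get
\begin{equation}\label{rows}
\sum_jc_jD_{ij}=\sum_jc_j,\qquad \sum_jc_j\tau_jD_{ij}=0.
\end{equation}
Both signs occur among the $\tau_j$. Since $D_{ii}=0$, the second equation shows that each
sign occurs at least twice. After relabeling, and replacing $\tau$ by $-\tau$ if necessary, we have
$$\tau_1,\tau_2,\tau_3\ge0,\qquad \tau_4=-\sigma_4,\quad\tau_5=-\sigma_5,\qquad
\sigma_4\ge\sigma_5>0.$$

\begin{lemma}[A3]
$c_4=c_5$, $\sigma_4=\sigma_5$, and $D_{k4}=D_{k5}$ for $k=1,2,3$.
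\end{lemma}

\startproof
Let $R=c_5\sigma_5/(c_4\sigma_4)$. For $k\le3$, Equation \ref{factor} gives
$$\frac{D_{k4}}{D_{k5}}=\Big(\frac{c_5(1+\sigma_5\tau_k)}{c_4(1+\sigma_4\tau_k)}\Big)^{1/r}\ge R^{1/r}.$$
The second part of Equation \ref{rows}, for $i=4,5$, gives
$$R=\frac{\sum_{k\le3}c_k\tau_kD_{k4}}{\sum_{k\le3}c_k\tau_kD_{k5}}\ge R^{1/r}.$$
Since $r>1$, we get $R\ge1$. Hence $c_5\ge c_4$ and $D_{k4}\ge D_{k5}$. The first part of
Equation \ref{rows} says that
$$(c_5-c_4)D_{45}+\sum_{k\le3}c_k(D_{k4}-D_{k5})=0.$$
So every term vanishes. Then $R=1$, and $\sigma_4=\sigma_5$.
\endproof

\subsection{The Equatorial Triangle}

By Lemma A3 we may assume that $q_1,q_2,q_3$ lie on the equator and that $q_4,q_5$ are
mirror images in it. Write $\sigma=\sigma_4$ and $m=(q_4+q_5)/2$. Equation \ref{factor}
gives $\sigma<1$. Below, $\{i,j,k\}=\{1,2,3\}$, and $\propto$ denotes equality up to a
positive factor independent of $k$. Define
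$$w_k=\frac{c_k\tau_k}{2c_4\sigma}\in[0,1),\qquad \mu_k=c_k(\sigma+\tau_k)>0.$$
Equation \ref{rel} gives $\sum w_k=1$, $\sum w_kq_k=m$ and $\sum\mu_kq_k=0$. So the triangle
$q_1q_2q_3$ contains its circumcenter in its interior. Its angles $\theta_k$ are acute, and
$\mu_k\propto\sin2\theta_k$. Put
$$u_k=\sin^2\theta_k=\frac{D_{ij}}2,\qquad \xi_k=\cot\theta_k,\qquad d_k=D_{k4},\qquad
T_k=\frac{D_{45}D_{ij}}{d_id_j}.$$
Then $\mu_k\propto u_k\xi_k$ and $d_k\propto T_k/u_k$. Since $d_k=1-m\cdot q_k$, we also have
\begin{equation}\label{d45}
D_{45}=2(1-\|m\|^2)=2\sum w_kd_k .
\end{equation}
The cotangents satisfy $\xi_1\xi_2+\xi_2\xi_3+\xi_3\xi_1=1$. At least two $w_k$ are positive,
so we can define $\eta_k\propto w_k/u_k$ by the same normalization,
$\eta_1\eta_2+\eta_2\eta_3+\eta_3\eta_1=1$.

\begin{lemma}[A4]
There are constants $C>0$, $C_1\in\R$ and $C_2>0$ such that
$$T_k=\frac4{1+\eta_k^2},\qquad T_k^r=1+\frac{Cu_k^p}{\xi_k},\qquad
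\eta_k=\xi_k\,(C_1+C_2T_k^{-r}).$$
\end{lemma}

\startproof
Write $w_k=Nu_k\eta_k$. Then $d_k=w_iD_{ik}+w_jD_{jk}=2Nu_iu_j(\eta_i+\eta_j)$, and Equation
\ref{d45} gives $D_{45}=8N^2u_1u_2u_3$. Since $(\eta_k+\eta_i)(\eta_k+\eta_j)=1+\eta_k^2$,
the first identity follows.

Next, Equation \ref{factor} gives
$$T_k^r=\frac{(1+\sigma\tau_i)(1+\sigma\tau_j)}{(1-\sigma^2)(1-\tau_i\tau_j)}.$$
The numerator exceeds the denominator by $(\sigma+\tau_i)(\sigma+\tau_j)$. Therefore
$T_k^r-1=\mu_i\mu_jD_{ij}^r/(1-\sigma^2)\propto u_k^r/\mu_k$, which is the second identity.

Finally, put $n_k=(1+\sigma\tau_k)/(\sigma+\tau_k)$ and $\lambda=1/(c_4(1-\sigma^2))$. The
formula for $T_k^r$, the definitions, and Equation \ref{factor} give, respectively,
\begin{equation}\label{nk}
n_k=n_1n_2n_3(1-T_k^{-r}),\quad
\frac{2w_k}{\mu_k}=\lambda\Big(\frac1\sigma-n_k\Big),\quad
\Big(\frac{D_{45}}{d_k}\Big)^r=\lambda\mu_kn_k.
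\end{equation}
Since $\eta_k/\xi_k\propto w_k/\mu_k$, the first two of these give the third identity.
\endproof

\subsection{The Second Mirror}

We now show that the triangle is isosceles. Suppose instead that $\theta_1<\theta_2<\theta_3$.

\begin{lemma}[A5]
$T_1>3/2$ and $u_1>3/8$.
\end{lemma}

\startproof
By Lemma A4, $T_k$ strictly increases with $k$, while $\eta_k$ and $\rho_k=\eta_k/\xi_k$ strictly
decrease. Thus $3\eta_3^2\le1$, and so $T_3\ge3$. The triples $\xi$ and $\eta$ have the same
normalization, so $\rho_1>1$. Now
$$\frac{T_k}{u_k}=\frac4{1+(\rho_k^2-1)\cos^2\theta_k}.$$
This is smallest for $k=1$, where it is less than $4$. Hence $u_1>T_1/4$, and $d_1$ is the smallest
$d_k$. By Equation \ref{d45}, $D_{45}\ge2d_1$. Equation \ref{nk} now gives
$$2>2w_1\ge\mu_1\Big(\frac{2w_1}{\mu_1}-\frac{2w_3}{\mu_3}\Big)
=\Big(\frac{D_{45}}{d_1}\Big)^r\Big(\frac{n_3}{n_1}-1\Big)
\ge2^r\Big(\frac{1-3^{-r}}{1-T_1^{-r}}-1\Big).$$
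If $T_1\le3/2$, the right side is at least $2^r(2^r-1)/(3^r-2^r)$. This is at least $2$,
because $4^r+2^r\ge2\cdot3^r$. So $T_1>3/2$, and $u_1>3/8$.
\endproof

Suppose that $z_1,z_2,z_3$ satisfy $z_1z_2+z_2z_3+z_3z_1=1$. The cubic with these roots can be
rewritten as
$$z_k=(z_1+z_2+z_3)-\frac{(z_1+z_2)(z_2+z_3)(z_3+z_1)}{1+z_k^2}.$$
Applying this to $\xi$ and to $\eta$, we find constants $e,e'$ and $\kappa,\kappa'>0$ with
$$\xi_k=\ell(u_k),\quad\hbox{where }\ell(u)=e-\kappa u,\qquad\hbox{and}\qquad \eta_k=e'-\kappa'T_k.$$
Here $\kappa=(\xi_2+\xi_3)/u_1$, and $\ell>0$ on $[u_1,u_3]$. Put $W(u)=Cu^p/\ell(u)$, so that
$T_k^r=1+W(u_k)$. By Lemma A4, the function
\begin{equation}\label{convex}
\kappa'(1+W)^{1/r}+C_2\,\frac{\ell}{1+W}
\end{equation}
agrees with the affine function $e'-C_1\ell$ at the three points $u_1,u_2,u_3$. The next lemma shows that
this is impossible.

\begin{lemma}[A6]
Both terms of (\ref{convex}) are strictly convex on $[u_1,u_3]$.
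\end{lemma}

\startproof
Put $Y=\kappa u/\ell$. Both $W$ and $Y$ increase with $u$. By Lemma A5,
$W>(3/2)^r-1>r/2$. At $u_1$ we have $Y=(\xi_2+\xi_3)/\xi_1$ and $\xi_1^2<5/3$, and so
$$1=\xi_1(\xi_2+\xi_3)+\xi_2\xi_3\le\tfrac53\,(Y+Y^2/4).$$
Hence $Y>1/2$ throughout. Differentiation gives
$$uW'=(p+Y)W,\qquad u^2W''=\big((p+Y)^2-p+Y^2\big)W.$$
Therefore
$$WW''-\Big(1-\frac1r\Big)(W')^2=\frac{W^2}{u^2}\Big(\frac{(p+Y)^2}r-p+Y^2\Big)>0,$$
because $(p+Y)^2>p^2+p=pr$. In particular $W''>0$. So
$(1+W)W''>(1-1/r)(W')^2$, which says that $(1+W)^{1/r}$ has positive second derivative.

For the second term, we compute
$$\Big(\frac\ell{1+W}\Big)''=\frac{\ell W}{u^2(1+W)^3}\Big(2W(p+Y)^2-p(p-1)(1+W)\Big).$$
This is clearly positive for $p\le1$. For $p>1$ it is positive because $W>r/2>1$.
\endproof

So two angles agree, say $\theta_2=\theta_3$ after relabeling. Lemma A4 gives $T_2=T_3$, then
$\eta_2=\eta_3$, and hence $w_2=w_3$. Thus both $q_2+q_3$ and $q_4+q_5=2m$ are multiples of $q_1$.
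The chords $q_2q_3$ and $q_4q_5$ are perpendicular to $q_1$ and to each other. So the configuration
is isometric to some $X(a,b)$, and Theorem \ref{symm} is proved.

\section{The Outer Theorem}

\guide{This is Part 2. We fix an outer critical point $(a,b)$.}

\subsection{Exponents up to $21/2$}

Put $\epsilon=2b-1$ and $w=|a|(1+b)/(1+|a|b)$. Both lie in $(0,1)$, and $1-x=1/(1-w)$. Since
$\psi(a)>1$, the first part of Equation \ref{crit} gives $2b\ge(1-w)^{-r}\ge1+rw$. So $w\le\epsilon/r$.
The second part gives
$$-\psi(b)=2w\Big(\frac{1+b}{1+|a|b}\Big)^p\le\frac{2\epsilon}r\,(3/2)^p\,(1+\epsilon/3)^p.$$
On the other hand, by Jensen's inequality,
\begin{align*}
-\psi(b)=\frac{1+\epsilon}{(1-\epsilon)^r}-1&\ge(r+1)\int_0^\epsilon(1-u)^{-r}\,du\\
&\ge(r+1)\,\epsilon\,(1-\epsilon/2)^{-r}\ge(r+1)\,\epsilon\,(1+\epsilon/3)^p.
\end{align*}
Hence $(p+1)(p+2)\le2(3/2)^p$. But the logarithm of the left side divided by the right side is
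concave. It vanishes at $p=0$, and it is positive at $p=21/2$, where the two sides are $143.75$ and
$141.2\ldots$ So there is no outer critical point for $0<p\le21/2$.

\subsection{Larger Exponents}

With weights $b/(1+b)$ and $1/(1+b)$, the numbers $1+a$ and $1-ab$ have arithmetic mean $1$,
and hence geometric mean at most $1$. The AM--GM inequality with the same weights gives
$$2(1+a)^{-p}+4(1-ab)^{-p}\ge\Lambda(b):=4(1+b)(2b)^{-b/(1+b)}.$$
We have $(\log\Lambda)'=-\log(2b)/(1+b)^2<0$. If $b\le1/\sqrt2$, then
$E_p(a,b)>\Lambda(1/\sqrt2)>5.91$. Otherwise $(2-2b^2)^{-p}>1$, and so $E_p(a,b)>1+\Lambda(1)>6.6$.
By Lemma \ref{pyr}, $(a,b)$ is not a minimizer when $p\ge21/2$.

\section{The Small Exponent Theorem}

\guide{This is Part 3. We fix $p\le5$ and an inner critical point $(a,b)$.}

\subsection{A Change of Variables}

Put
$$\alpha=\frac x{1-x},\qquad \beta=\frac y{1-y},\qquad \delta=\beta-\alpha=\frac{b-a}{1-ab}\in[0,\tfrac12).$$
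Then $a=\alpha/(1+\beta)$ and $b=\beta/(1+\alpha)$. Equation \ref{crit} says that
$$U:=2\beta(1+\alpha)^p=\psi(a),\qquad V:=2\alpha(1+\beta)^p=\psi(b).$$
With $m_\pm=(2\pm2\delta)^{-r}$, this becomes
\begin{equation}\label{UV}
U+m_+V=1,\qquad V+m_-U=1.
\end{equation}
In particular $U<1$ and $\beta<1/2$. Define
$$Q(u)=\frac{(1+u)^p-1}u,\qquad \Delta(\delta)=\frac{m_--m_+}{2\delta(1-m_+m_-)}.$$
Write $Q[\alpha,\beta]=(Q(\beta)-Q(\alpha))/\delta$, which means $Q'(\alpha)$ when $\delta=0$. We have
$U-V=2\delta(1-\alpha\beta\,Q[\alpha,\beta])$, while Equation \ref{UV} gives $U-V=2\delta\Delta$. So
\begin{equation}\label{diff}
\alpha\beta\,Q[\alpha,\beta]=1-\Delta(\delta)\qquad\hbox{if }\delta>0.
\end{equation}

\subsection{The Main Inequality}

\begin{lemma}[B]
$\alpha\beta\,Q[\alpha,\beta]<1-\Delta(\delta)$, including when $\delta=0$.
\end{lemma}

\startproof
The functions $(m_--m_+)/\delta$ and $1/(1-m_+m_-)$ are power series in $\delta^2$ with positive
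coefficients. So $\Delta$ is convex in $\delta^2$. Also $\Delta(1/2)=1$ and
$\Delta_0:=\Delta(0)=r/(2^r-2^{-r})<1$. Hence
\begin{equation}\label{chord}
1-\Delta(\delta)\ge(1-\Delta_0)(1-4\delta^2)>0.
\end{equation}
For $p\le1$ the function $Q$ is nonincreasing, and we are done.

Let $1<p\le5$, and put $\kappa=(p-1)/2$. Since $Q(u)=p\int_0^1(1+uz)^{p-1}dz$, the ratio $Q'/Q$ is $p-1$
times the mean of $z/(1+uz)$ against the weight $(1+uz)^{p-1}$. This mean increases with $p$, because
$z/(1+uz)$ and $\log(1+uz)$ both increase with $z$. At $p=5$ it is at most $1/2$, because then
$2Q-Q'=5u^2+6u^3+2u^4$. So $Q'\le\kappa Q$. As $\kappa\delta\le1$, we get
$$Q[\alpha,\beta]\le\kappa\,Q(\alpha)(1+2\delta).$$
From $U<1$ and $\beta<1/2$ we get $1-2\delta>2\alpha\beta\,(2+Q(\alpha))$. Also
$Q(\alpha)\le2(1.5^5-1)<13.2$. Therefore
$$\alpha\beta\,Q[\alpha,\beta]<\frac{\kappa\,Q(\alpha)}{2(2+Q(\alpha))}(1-4\delta^2)<0.22\,(p-1)(1-4\delta^2).$$
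By Equation \ref{chord}, it remains to check that $0.22(r-2)+\Delta_0<1$ for $2\le r\le6$. We use
$\Delta_0\le\frac{16}{15}r2^{-r}$. On $[2,4]$ the sum is at most $0.44+8/15<1$. On $[4,6]$ our upper
bound for the sum is convex, and its values at the endpoints are $0.70\ldots$ and $0.98$.
\endproof

Lemma B and Equation \ref{diff} force $\delta=0$, so $a=b=h$. Put $m=2^{-r}$. By Equations \ref{height}
and \ref{UV},
$$1-\alpha^2Q'(\alpha)=\frac{1-ph}{(1-h)^p}=\frac{(1-h)(1-ph)}{2h(1+m)},\qquad \chi(h)=m\,\frac{1+ph}{1-h}.$$
Lemma B says that the first quantity exceeds $\Delta_0=rm/(1-m^2)$. Hence
$$(1-h^2)\,g(h)=(1-m)(1-h)(1-ph)-2rhm>0.$$
By Lemma \ref{hess}, $(h,h)$ is not a local minimum.

\section{The Large Exponent Theorem}

\guide{This is Part 4. We fix $p\ge15/2$ and an inner critical point with $a<b$. By Lemma \ref{hess}
it suffices to show that $H<1$.}

\subsection{Simplifying the Hessian}

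Since $g(a)>0$, we have $a<1/p\le2/15$. Therefore
\begin{equation}\label{smalla}
1-\psi(a)\le2a\,(26/15)^{-17/2}<0.019\,a,\quad \psi(a)>0.997,\quad \chi(a)<0.044\,a.
\end{equation}
Put $V=\psi(b)\in(0,1)$, and define the increasing function
$$K(V)=\frac{V+(1-V)\log(1-V)}{V^2}=\sum_{n\ge0}\frac{V^n}{(n+1)(n+2)}.$$

\begin{lemma}[C1]
$H\le1.007\,p^2t+1-VK(V)$.
\end{lemma}

\startproof
Since $y\le b$, we have $ry\chi(a)\le0.044\,rt\le0.007\,p^2t$. Put $z=-\log2b$. By Equation \ref{crit},
$$z=-r\log(1-x)-\log\psi(a)\ge rx+rx^2/2+1-\psi(a).$$
By Equation \ref{smalla} and $a\le x$,
$$\chi(a)-(1-\psi(a))=\frac{1-\psi(a)}{\psi(a)}\Big(1-\psi(a)+\frac{ra}{1-a}\Big)\le\frac{ra^2}2\le\frac{rx^2}2.$$
Hence $rx+\chi(a)\le z$, and $H\le1.007\,p^2t+z\chi(b)$.

Now $V=1-e^{-v}$, where $v=z+r\log(2-2b)$. The convexity of $u\log u$ gives
$b\log2b+(1-b)\log(2-2b)\ge0$. Equivalently, $z(1+\frac{rb}{1-b})\le v$. So
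$z\chi(b)\le v/(e^v-1)=1-VK(V)$.
\endproof

Define $K_0(b)=K\big(1-2b(2-2b)^{-17/2}\big)$. This decreases in $b$, and $K_0(b)\le K(V)$. So it suffices to prove
\begin{equation}\label{goal}
1.007\,p^2t/V<K_0(b).
\end{equation}

\subsection{Two Consequences of the Critical Equations}

Define $l>0$ by $e^{2l}=(1+b)/(1+a)=1+b-x$.

\begin{lemma}[C2]
$\displaystyle p^2t\le\frac V{\psi(a)}\Big(\frac{p\sinh l}{\sinh pl}\Big)^2<1$.
\end{lemma}

\startproof
Define $\omega>0$ by $e^{2\omega}=\psi(a)/V$. Dividing the two parts of Equation \ref{crit}, we get
$b=\sqrt t\,e^{rl+\omega}$ and $a=\sqrt t\,e^{-rl-\omega}$. Substituting into
$(1+b)e^{-l}=(1+a)e^l$ gives
$$\sqrt t=\frac{\sinh l}{\sinh(pl+\omega)}.$$
Now use $\sinh(pl+\omega)\ge e^\omega\sinh pl$ and $\sinh pl>p\sinh l$.
\endproof

\begin{lemma}[C3]
$b>0.216$.
\end{lemma}

\startproof
Put $A=px$. Since $x<y$ and $p^2xy<1$, we have $A<1$. By Equation \ref{crit},
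$$\frac1y=1+\frac{1-x}b=1+\frac{2}{\psi(a)}(1-A/p)^{-p}.$$
As $(1-A/p)^{-p}$ decreases in $p$, it follows that
$$1>p^2t=A\cdot py\ge\frac{7.5\,A}{1+2.01\,(1-A/7.5)^{-7.5}}.$$
The right side is log-concave in $A$. It exceeds $1.01$ at $A=0.7$, and it exceeds $1.09$ at $A=1$. So $A<0.7$, and
$$2b>0.997\,(1-0.7/p)^{p+1}\ge0.997\,(1-0.7/7.5)^{8.5}>0.433.$$
This gives the bound.
\endproof

\subsection{Proof of Equation \ref{goal}}

\noindent{\bf Case 1: $0.216\le b\le0.35$.}
Equation \ref{crit} gives $1-x\ge(2b)^{2/17}$. So
$$l\ge l_0(b):=\tfrac12\log\big(b+(2b)^{2/17}\big)>0.$$
The function $p\sinh l/\sinh pl$ decreases in both $p$ and $l$. By Lemma C2, the left side of
Equation \ref{goal} is at most
$$L(b)=1.011\Big(\frac{7.5\sinh l_0(b)}{\sinh(7.5\,l_0(b))}\Big)^2.$$
Both $L$ and $K_0$ decrease in $b$, so the following table finishes this case.
$$\begin{array}{c|c|c}
[b_1,b_2]&L(b_1)&K_0(b_2)\\ \hline
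{}[0.216,\,0.24]&<0.952&>0.953\\
{}[0.24,\,0.29]&<0.918&>0.920\\
{}[0.29,\,0.35]&<0.836&>0.853
\end{array}$$

\noindent{\bf Case 2: $0.35\le b<0.5$.}
The second part of Equation \ref{crit} gives $2t\le bV(1+b)^{-r}$. The function $p^2(1+b)^{-p}$ decreases
in $p$, because $p\log(1+b)>2$. So the left side of Equation \ref{goal} is at most
$$28.33\,b\,(1+b)^{-17/2}.$$
This is convex on $[0.35,0.5]$, and its values at the endpoints are less than $0.774$ and $0.452$.

Since $v/(e^v-1)\le e^{-v/2}$ for $v>0$, we have
$$K_0(b)\ge\frac1{1+e^{-v_0/2}},\qquad v_0=-\log2b+\tfrac{17}2\log(2-2b).$$
On our interval $v_0$ is concave and nonnegative, so this lower bound is concave. Its values at the endpoints
are $0.784\ldots$ and $0.5$. Hence it lies above the convex upper bound throughout. This proves Equation
\ref{goal}, and the theorem.

\section{The Monotonicity Theorem}

\guide{This is Part 5. We fix $p\ge5$ and an inner local minimum $(a,b)$.}

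\subsection{Reduction to One Variable}

Put $k(D)=D^{-p}\log D$. The theorem asserts that
$$2k(1+a)+4k(1-t)+k(2-2a^2)+2k(1+b)+k(2-2b^2)>k(2)+3k(3/2).$$
Since $k$ decreases on $[3/2,2]$, we have $k(2-2a^2)\ge k(2)$. Equation \ref{grad} and $\psi(a)<1$ give
$(1+a)^{-r}>2b(1-t)^{-r}$. Using $D\log D\ge D-1$, we get
$$2k(1+a)+4k(1-t)\ge2a(1+a)^{-r}-4t(1-t)^{-r}>0.$$

Next, since $r\ge6$, we have $1-\psi(1/r)\le(2/r)(5/3)^{-6}<0.1/r$. So $\chi(1/r)<0.23/r$, and
$g(1/r)=\frac1{r+1}-\chi(1/r)>0$. Lemma \ref{hess} now gives $b>1/r$. So the theorem follows from the next lemma.

\begin{lemma}[D]
If $p\ge5$ and $1/r<b\le1/2$, then $$2k(1+b)+k(2-2b^2)\ge3k(3/2).$$
\end{lemma}

\subsection{Proof of Lemma D}

After multiplying by $(3/2)^p$, the inequality reads $\phi(p)\ge3\log(3/2)=1.216\ldots$, where
$$\phi(p)=2\log(1+b)\Big(\frac{3/2}{1+b}\Big)^p+\log(2-2b^2)\Big(\frac{3/2}{2-2b^2}\Big)^p.$$

\noindent{\bf Case 1: $b\le0.15$.} Since $p>1/b-1$,
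$$\phi(p)\ge2\log(1+b)\Big(\frac{3/2}{1+b}\Big)^{1/b-1}.$$
The right side has logarithmic derivative at most $1/b-0.26/b^2<0$. At $b=0.15$ it exceeds $1.25$.

\medskip\noindent{\bf Case 2: $b\ge0.15$.} The function $\phi$ is convex in $p$. The numbers $1+b$, $1+b$, $2-2b^2$
have mean at most $3/2$, so $\phi(0)\le3\log(3/2)$ by AM--GM. It therefore suffices to treat $p=5$.
In this case $3k(3/2)<0.1602$.

Suppose that $0.15\le b\le0.3$. Since $k$ first increases and then decreases,
$$k(1+b)\ge\min\big(k(1.15),k(1.3)\big)>0.0694,\qquad k(2-2b^2)\ge k(2)>0.0216.$$
So the left side in Lemma D exceeds $0.1604$.

Suppose finally that $0.3\le b\le0.5$. Put $j(D)=-k'(D)=D^{-6}(5\log D-1)$. Then
$$j'=D^{-7}(11-30\log D),\qquad j''=D^{-8}(210\log D-107).$$
So $j$ is concave on $[1.3,1.5]$ and decreasing on $[1.5,2]$. Also $j(1.3)>0.064>0.6\,j(1.5)$. Hence
$$j(1+b)\ge2b\,j(3/2)\ge2b\,j(2-2b^2).$$
This says that $2k(1+b)+k(2-2b^2)$ is nonincreasing on $[0.3,0.5]$. At $b=1/2$ it equals $3k(3/2)$.
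\endproof

\section{References}
\begingroup\small\setlength{\parindent}{0pt}\setlength{\parskip}{6pt}

[{\bf BBCGKS}] B. Ballinger, G. Blekherman, H. Cohn, N. Giansiracusa, E. Kelly, A. Sch\"urmann,
{\it Experimental study of energy-minimizing point configurations on spheres\/},
Experiment. Math. {\bf 18} (2009), 257--283.

[{\bf BHS}] A. V. Bondarenko, D. P. Hardin, E. B. Saff,
{\it Mesh ratios for best-packing and limits of minimal energy configurations\/},
Acta Math. Hungar. {\bf 142} (2014), 118--131.

[{\bf DLT}] P. D. Dragnev, D. A. Legg, D. W. Townsend,
{\it Discrete logarithmic energy on the sphere\/}, Pacific J. Math. {\bf 207} (2002), 345--357.

[{\bf DM}] P. D. Dragnev, O. R. Musin,
{\it Log-optimal $(d+2)$-configurations in $d$-dimensions\/}, arXiv:1909.09909.

[{\bf KLT}] L. Kryvonos, L. Liehr, M. A. Taylor,
{\it Energy minimization for eight points on the sphere\/}, arXiv:2609.22077.

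[{\bf MKS}] T. W. Melnyk, O. Knop, W. R. Smith,
{\it Extremal arrangements of points and unit charges on a sphere: equilibrium configurations revisited\/},
Canad. J. Chem. {\bf 55} (1977), 1745--1761.

[{\bf S1}] R. E. Schwartz, {\it The five-electron case of Thomson's problem\/},
Experiment. Math. {\bf 22} (2013), 157--186.

[{\bf S2}] R. E. Schwartz,
{\it Divide and conquer: a distributed approach to five point energy minimization\/}, arXiv:2301.05090.

[{\bf Th}] J. J. Thomson, {\it On the structure of the atom\/}, Philos. Mag. (6) {\bf 7} (1904), 237--265.

\endgroup
\end{document}
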